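\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
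\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\VCyc}{VCyc}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\title{The Farrell-Hsiang method without a dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bartels and L\"uck proved the Farrell-Jones Conjecture in $K$- and $L$-theory for Farrell-Hsiang groups. These are defined by contracting maps to simplicial complexes of uniformly bounded dimension. We remove the uniform bound: it suffices that the product of dimension and Lipschitz constant tends to zero, and this threshold is sharp. We also prove a criterion in which no dimension occurs. It implies that residually finite groups of subexponential growth satisfy the conjecture rationally.
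\end{abstract}

\maketitle

\section*{Introduction}

Farrell and Hsiang~\cite{FH} studied Whitehead groups of flat manifolds by passing to finite covers, where a given class becomes controlled, and returning by induction from hyperelementary subgroups. Bartels and L\"uck~\cite{BL} turned this argument into a criterion for the Farrell-Jones Conjecture. For a group $G$ and a family $\cF$ of subgroups, the conjecture says that the assembly maps
\[
 H^G_*(E_\cF G;\bK_\cA)\to K_*\bigl(\textstyle\int_G\cA\bigr),\qquad
 H^G_*(E_\cF G;\bL_\cA)\to L^{\langle-\infty\rangle}_*\bigl(\textstyle\int_G\cA\bigr)
\]
are bijective for every additive $G$-category $\cA$, with involution in the second case~\cite{BR}. The criterion asks for arbitrarily contracting maps from $G$ to simplicial complexes whose dimension is at most a number $N$ fixed in advance.

The criterion has since been combined with flow methods by Wegner~\cite{Weg}, carried over to $A$-theory~\cite{UW,KUWW}, and extended to localizing invariants with coefficients in $\infty$-categories by Bunke-Kasprowski-Winges~\cite{BKW} and Reis~\cite{Reis}. All these versions keep the number $N$, which enters through an induction over skeleta. Finite dimensionality has been relaxed in neighboring problems, by finite decomposition complexity for bounded rigidity~\cite{GTY} and by finite dynamical complexity for operator $K$-theory~\cite{GWY}.

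We show that $N$ need not be bounded. Our main theorem has two alternative hypotheses. The first asks only that the Lipschitz constants $\varepsilon$ and the dimensions $N$ satisfy $(N+1)\varepsilon\to0$. This contains the theorem of Bartels and L\"uck, in both $K$- and $L$-theory, and it becomes false if $(N+1)\varepsilon$ is merely bounded. The second asks for covers of $G$ such that long paths meet few members per unit of length, and puts no uniform bound on the multiplicity. In the Appendix we construct such covers for a class of amenable groups containing all groups of subexponential growth. Residually finite groups in this class satisfy the conjecture for the family $\VCyc$ of virtually cyclic subgroups rationally, and residually $p$ groups satisfy it after inverting $p$. For the Grigorchuk group and other bounded self-similar groups the integral conjecture is due to Bartholdi~\cite{Bar}; our argument does not use self-similarity.

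The induction from finite quotients is that of~\cite{BL}. What is new is the proof that controlled classes vanish. We represent classes by acyclic complexes whose generators have a position in $G$ and a height. We tensor these with an infinite resolution that has one index for each vertex of the complex or member of the cover, and we record the geometry in the heights. All vertices are treated at once, so no control is lost from one skeleton to the next. Several ingredients have precedents. Efimov~\cite{Ef} resolves categories by directed ones in a similar way. The resolution is modeled on the matrix factorizations of Eisenbud~\cite{Eis}, and the filtration by finite sets of vertices resembles the one used for Bernoulli shifts by Kranz-Nishikawa~\cite{KN}. The passage to $L$-theory is a categorical form of the multiplicative hyperbolic construction of~\cite{BLB}. The covers come from the random shifts of Miller-Peng-Xu~\cite{MPX}.

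Two limitations should be stated. Our coefficients are $\IZ$-linear and our transfers have finite fibers, so we do not recover all of~\cite{BKW}. Moreover, a criterion for $\VCyc$ by contracting maps with no restriction at all on the dimension would prove the conjecture for all amenable groups. We neither prove nor disprove this.

\section{Weak Farrell-Hsiang groups}

Throughout, $G$ is a finitely generated group with a left invariant word metric $d_G$, and $\cF$ is a family of subgroups. We write $B_R$ for the closed ball of radius $R$ about $1$. A \emph{path of length $\ell$} is a sequence $y_0,\dots,y_\ell$ in which consecutive points have distance at most $1$. The $l^1$-metric on a simplicial complex is $d^1(x,x')=\sum_v|x_v-x'_v|$, in barycentric coordinates. A finite group is \emph{$q$-hyperelementary} if it has a cyclic normal subgroup whose index is a power of the prime $q$, and \emph{hyperelementary} if this holds for some $q$.

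\begin{definition}\label{def:small}
A subgroup $H\subseteq G$ of finite index is \emph{$n$-small} with respect to $\cF$ if at least one of the following holds.
\begin{enumerate}[(a)]
\item There are a simplicial complex $E$ of some finite dimension $N$, a simplicial $H$-action on $E$ with stabilizers in $\cF$, and an $H$-map $f\colon G\to E$ such that
\[
 d^1(f(y),f(y'))\le\frac{d_G(y,y')}{n(N+1)}\qquad\text{for all }y,y'\in G.
\]
\item The family $\cF$ is closed under passing to overgroups of finite index, and there are an $H$-set $V$ with stabilizers in $\cF$, subsets $U_v\subseteq G$ with $gU_v=U_{gv}$ for $g\in H$, and a constant $C$ with the following properties. Every set of diameter at most $n$ lies in some $U_v$. Every path of length $\ell$ meets $U_v$ for at most $C+\ell/n$ indices $v$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:weak}
We call $G$ a \emph{weak Farrell-Hsiang group} with respect to $\cF$ if for every $n\ge1$ there is an epimorphism $\alpha_n\colon G\to F_n$ onto a finite group such that $\ol J:=\alpha_n^{-1}(J)$ is $n$-small for every hyperelementary subgroup $J\subseteq F_n$.
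\end{definition}

The numbers $N$ and $C$ may depend on $n$ and $J$ in any way.

\begin{theorem}[Main Theorem]\label{thm:main}
A weak Farrell-Hsiang group with respect to $\cF$ satisfies the $K$- and $L$-theoretic Farrell-Jones Conjecture with coefficients in additive categories with respect to $\cF$.
\end{theorem}

\begin{remark}
The maps in~\cite[Definition~1.1]{BL} are $\frac1n$-Lipschitz for $n\ge2$. So Farrell-Hsiang groups are weak Farrell-Hsiang groups, and this remains true if the constant $N$ there is replaced by any sequence $N_n$ with $\liminf N_n/n=0$. Example~\ref{ex:sharp} shows that the threshold in~(a) is sharp. Example~\ref{ex:strict} is a weak Farrell-Hsiang group that is not a Farrell-Hsiang group for the same family.
\end{remark}

\section{Categorical preliminaries}

\subsection{Conventions}
By a \emph{category} we mean a small idempotent complete $\IZ$-linear stable $\infty$-category. A dg category, in particular a ring or an additive category, stands for its category of perfect modules. Tensor products are over $\IZ$. The dg categories that we construct have torsion-free morphism complexes, so their tensor products can be formed naively. Angle brackets denote generated thick subcategories. An \emph{exact sequence} consists of a thick subcategory, the ambient category, and the idempotent completed Verdier quotient. An $H$-category is a functor $\cB$ on $BH$, and $\cB_{hH}$ is its colimit. For an additive $H$-category this is $\int_H\cB$, see~\cite[Section~1]{BKW}. Tensor products and the functors $(-)_{hH}$ preserve filtered colimits and exact sequences.

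Let $\bK$ be non-connective $K$-theory~\cite{BGT}. For a category with duality let $\bL$ be the Karoubi-localizing $L$-theory of the associated quadratic Poincar\'e structure~\cite{CDH2,CDH4}. We use the following known properties. Both functors preserve filtered colimits and send exact sequences to cofiber sequences; for $\bL$ the functors must preserve the dualities. The functor $\bL$ vanishes on hyperbolic and metabolic categories. On additive categories, $\bK$ and $\bL$ are the functors of the Farrell-Jones Conjecture; in particular $\bL$ is $L^{\langle-\infty\rangle}$, compare~\cite{LNS}.

\subsection{Obstruction spectra}
Fix the coefficients $\cA$. We treat the \emph{$K$-case} and the \emph{$L$-case} together. For $H\subseteq G$ and an $H$-category $\cB$, let $\Ob_H(\cB)$ in the $K$-case be the cofiber of the assembly map
\[
 \colim_{H/H',\ H'\in\cF}\bK\bigl((\cB\otimes\cA)_{hH'}\bigr)\longrightarrow\bK\bigl((\cB\otimes\cA)_{hH}\bigr).
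\]
In the $L$-case $\cB$ carries a duality and we use $\bL$. We have to prove $\Ob_G(\IZ)=0$.

The functor $\Ob_H$ inherits the listed properties of $\bK$ or $\bL$. It vanishes if $H\in\cF$. For $H'\subseteq H$ and $\ind_{H'}^H\cB=\bigoplus_{H/H'}\cB$ we have $\Ob_H(\ind_{H'}^H\cB)\simeq\Ob_{H'}(\cB)$, because $E_\cF H$ restricts to the corresponding classifying space of $H'$. This has two consequences. First, if $H$ has finite index in $G$, the diagonal functor $\cB\to\ind_H^G\cB$ induces a natural map $\res_H\colon\Ob_G(\cB)\to\Ob_H(\cB)$. Second, we obtain:

\begin{lemma}\label{lem:induced}
Let $\cB$ be the orthogonal sum of subcategories that are permuted by $H$ with stabilizers in $\cF$. In the $L$-case assume that each of them is invariant under the duality. Then $\Ob_H(\cB)=0$.\qed
\end{lemma}

For an $H$-category $\cB$ without duality let $\Sq\cB=\cB\otimes\cB^\op$, with the duality that interchanges the factors. Put
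\[
 \Omega_H(\cB):=\Ob_H(\cB)\ \text{ in the $K$-case},\qquad
 \Omega_H(\cB):=\Ob_H(\Sq\cB)\ \text{ in the $L$-case}.
\]
Since $\Sq\IZ=\IZ$, we have $\Omega_H(\IZ)=\Ob_H(\IZ)$ in both cases.

\begin{lemma}\label{lem:Omega}
The functor $\Omega_H$ preserves filtered colimits and sends exact sequences to cofiber sequences.
\end{lemma}

\begin{proof}
Only exactness in the $L$-case needs an argument. Let $\cB'\to\cB\to\cB''$ be exact, and let $\cK=\langle\cB'\otimes\cB^\op,\cB\otimes\cB'^\op\rangle$. Then $\Sq\cB/\cK\simeq\Sq\cB''$. The quotient $\cK/\Sq\cB'$ is the orthogonal sum of $\cB'\otimes\cB''^\op$ and $\cB''\otimes\cB'^\op$. The duality interchanges these summands, so this quotient is hyperbolic and $\Ob_H$ vanishes on it.
\end{proof}

\subsection{Transverse families}
Let $V$ be an $H$-set and $\cC$ an $H$-category. Suppose given thick subcategories $\cC_S$, for finite $S\subseteq V$, that increase with $S$ and satisfy $g\cC_S=\cC_{gS}$. Let $\Gamma_S$ be the colocalization of $\Ind\cC$ onto $\Ind\cC_S$. We call the family \emph{transverse} if $\Gamma_S(\cC_{S'})\subseteq\Ind\cC_{S\cap S'}$ for all $S,S'$. Equivalently, the canonical maps $\Gamma_{S\cap S'}\to\Gamma_S\Gamma_{S'}$ are equivalences. In particular the $\Gamma_S$ then commute.

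Let $\Sigma\ni\emptyset$ be an $H$-invariant collection of finite subsets of $V$ that is closed under taking subsets. Put $\cC[\Sigma]=\langle\cC_S\mid S\in\Sigma\rangle$ in the $K$-case and $\cC[\Sigma]=\langle\Sq\cC_S\mid S\in\Sigma\rangle\subseteq\Sq\cC$ in the $L$-case.

\begin{lemma}\label{lem:transverse}
If the family is transverse and the stabilizer of every non-empty $S\in\Sigma$ belongs to $\cF$, then $\Omega_H(\cC_\emptyset)\to\Ob_H(\cC[\Sigma])$ is an equivalence.
\end{lemma}

\begin{proof}
Consider the $K$-case. Filter $\cC[\Sigma]$ by $\cC^j=\langle\cC_S\mid S\in\Sigma,\ |S|\le j\rangle$. Let $S\in\Sigma$ have $j\ge1$ elements and let $Y\in\cC_S$. Apply to $Y$ successively the functors $\operatorname{cofib}(\Gamma_{S\setminus v}\to\id)$, $v\in S$, and call the result $Y'$. Then $Y'\in\Ind\cC_S$, the fiber of $Y\to Y'$ lies in $\Ind\cC^{j-1}$, and $\Gamma_{S\setminus v}Y'=0$ for all $v\in S$. Hence $\Gamma_{S'}Y'=\Gamma_{S\cap S'}Y'=0$ whenever $S'\not\supseteq S$. So $Y'$ is right orthogonal to $\cC^{j-1}$ and represents the morphisms into $Y$ in $\cC^j/\cC^{j-1}$. These morphisms vanish on $\cC_{S'}$ if $|S'|=j$ and $S'\ne S$. Thus $\cC^j/\cC^{j-1}$ is the orthogonal sum of the images of the $\cC_S$ with $|S|=j$, and Lemma~\ref{lem:induced} applies to it.

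For the $L$-case view the $\Gamma_S$ as bimodules. The colocalizations of $\cC^\op$ are given by the same bimodules, composed in the reverse order. The colocalizations of a tensor product are the tensor products of those of the factors. So the categories $\cC_S\otimes\cC_{S'}^\op$ form a transverse family indexed by the finite subsets of $V\amalg V$. Apply the argument above to the pairs $(S,S')$ with $S\cup S'\in\Sigma$. The resulting filtration of $\cC[\Sigma]$ is invariant under the duality. In each quotient collect the summands with the same union $S\cup S'$. These sums are invariant under the duality, so Lemma~\ref{lem:induced} applies again.
\end{proof}

\section{The obstruction category $\cQ_\lambda$}

In this section we assume in the $L$-case that $\cF$ contains all subgroups of order two.

\subsection{Causal morphisms}
A \emph{labeled module} is a finitely generated free abelian group with a direct sum decomposition indexed by $G\times\IR$. In the label $(y,s)$ of a non-zero summand, $y$ is called a \emph{position} and $s$ a \emph{height}. A homomorphism of the underlying groups is \emph{$(\lambda,c)$-causal} if its component from $(y,s)$ to $(y',s')$ vanishes unless
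\[
 \lambda\, d_G(y,y')\le s-s'+c.
\]
The constants $c$ add under composition. If $c=0$ we say \emph{$\lambda$-causal}.

For $\lambda\in\{1,2\}$ let $\cE_\lambda$ be the additive category of labeled modules and $\lambda$-causal maps. Let $\cQ_\lambda$ be the dg category of bounded chain complexes over $\cE_\lambda$ that are acyclic as complexes of abelian groups. The group $G$ acts by translating positions. Forgetting labels is a $G$-functor $\cE_\lambda\to\IZ$.

\begin{lemma}\label{lem:Q}
The sequence $\cQ_\lambda\to\cE_\lambda\to\IZ$ is exact, and $\Omega_H(\cE_\lambda)=0$ for all $H\subseteq G$. Hence there are isomorphisms
\[
 \partial\colon\pi_i\Omega_H(\IZ)\xrightarrow{\ \cong\ }\pi_{i-1}\Omega_H(\cQ_\lambda),
\]
compatible with $\res_H$ and with the inclusion $\cQ_2\to\cQ_1$.
\end{lemma}

\begin{proof}
Let $P_{y,s}$ be $\IZ$ with label $(y,s)$. For $s'\le s$ the identity $P_{y,s}\to P_{y,s'}$ is causal and has its cone in $\cQ_\lambda$. Every homomorphism from a given labeled module to $P_{y,s'}$ is causal once $s'$ is small enough. So the ind-object $\colim_{s'\to-\infty}P_{y,s'}$ is right orthogonal to $\cQ_\lambda$, and the morphisms between the $P_{y,s}$ in the quotient are those of abelian groups. This proves exactness.

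The category $\cE_\lambda$ is the filtered union of the subcategories in which the heights lie in a given finite set. Causal maps never increase the height, and they preserve the position if they preserve the height. So each of these subcategories has a finite invariant filtration with quotients $\bigoplus_G\IZ$. By Lemma~\ref{lem:Omega} it remains to see that $\Omega_H(\bigoplus_G\IZ)=0$. In the $K$-case this is Lemma~\ref{lem:induced}. In the $L$-case collect the summands of $\Sq(\bigoplus_G\IZ)=\bigoplus_{G\times G}\IZ$ according to unordered pairs. Their stabilizers have order at most two.
\end{proof}

\subsection{Controlled contractions}
For $r\ge1$ we define a dg category $\cT_r$. An object is a complex $(X,d)$ in $\cQ_2$ together with a $(2,r)$-causal map $h$ of degree $1$ such that
\[
 dh+hd=1,\qquad h^2=0.
\]
Let $t$ be a central variable of degree $-2$. A morphism $X\to X'$ of degree $i$ is a sum $\varphi=\sum_{j\ge0}t^j\varphi_j$, where $\varphi_j$ has degree $i+2j$ and is $(2,jr)$-causal. The sum is finite because the complexes are bounded. The differential of $\varphi$ is
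\[
 (d'-th')\varphi-(-1)^i\varphi(d-th).
\]
It has square zero since $(d-th)^2=-t$ is central. We have $\cT_r\subseteq\cT_{r+1}$, and $\varphi\mapsto\varphi_0$ defines compatible $G$-functors $\pi\colon\cT_r\to\cQ_2$.

In the $K$-case let $\cT[r]\subseteq\cT_r$ be the full subcategory of objects whose positions form a set of diameter at most $r$. In the $L$-case let $\cT[r]\subseteq\Sq\cT_r$ be the full subcategory of pairs whose positions together form such a set.

\begin{lemma}\label{lem:T}
The functors $\pi$ induce an equivalence $\colim_r\Ob_G(\cT[r])\simeq\Omega_G(\cQ_2)$.
\end{lemma}

\begin{proof}
The union of the $\cT[r]$ is $\cT_\infty=\bigcup_r\cT_r$, respectively $\Sq\cT_\infty$. So it suffices to show that $\pi\colon\cT_\infty\to\cQ_2$ is a quasi-equivalence. Every homomorphism of labeled modules is $(2,c)$-causal for some $c$. Every object of $\cQ_2$ has a contraction $h$ as a complex of abelian groups, and $hdh$ is a contraction with square zero. So $\pi$ is surjective on objects. It is surjective on morphism complexes, with kernel $\bigoplus_{j\ge1}t^j\Hom_\IZ(X,X')$. The filtration of this kernel by powers of $t$ is finite in each degree and has acyclic quotients. Hence the kernel is acyclic.
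\end{proof}

\section{The core of the proof of the main theorem}\label{sec:core}

Both conditions in Definition~\ref{def:small} are used only through the following notion.

\begin{definition}\label{def:potential}
Let $H\subseteq G$ have finite index. An \emph{$r$-potential} for $H$ consists of an $H$-set $V$ and real numbers $p(T,y)$, for finite $T\subseteq V$ and $y\in G$, with the following properties.
\begin{enumerate}[(i)]
\item $p(\emptyset,y)=0$, and $p(gT,gy)=p(T,y)$ for $g\in H$.
\item The increments $\Delta_v(T,y):=p(T\cup\{v\},y)-p(T,y)$, $v\notin T$, lie in $[0,1]$.
\item $|p(T,y)-p(T,y')|\le d_G(y,y')/r$.
\end{enumerate}
Call $v$ \emph{idle} at $y$ if $\Delta_v(T,y)=0$ for all $T\not\ni v$, and \emph{full} at $y$ if $\Delta_v(T,y)=1$ for all $T\not\ni v$. For $A\subseteq G$ let $V(A)$ be the set of those $v$ that fail to be idle at some point of $A$. For non-empty $A$ of diameter at most $r$ we require in addition:
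\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item Some $v$ is full at all points of $A$.
\item $V(A)$ is finite, and the stabilizer in $H$ of each of its non-empty subsets belongs to $\cF$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:potential}
A $4r$-small subgroup admits an $r$-potential.
\end{lemma}

\begin{proof}
In case (a) let $V$ be the vertex set of $E$, and let $f_v$ be the coordinates of $f$. Put
\[
 c_v(y)=\min\bigl\{1,\max\{0,\,2(N+1)f_v(y)-\tfrac12\}\bigr\},\qquad p(T,y)=\sum_{v\in T}c_v(y).
\]
Conditions (i)--(iii) are immediate. Let $A$ have diameter at most $r$ and let $y_0\in A$. Each function $(N+1)f_v$ varies by at most $\frac14$ on $A$. Some $v$ has $(N+1)f_v(y_0)\ge1$, and then $c_v=1$ on $A$. If $c_v(y)>0$ for some $y\in A$, then $(N+1)f_v(y)>\frac14$ and so $f_v(y_0)>0$. Thus every non-empty subset of $V(A)$ spans a simplex, and its stabilizer fixes the barycenter.

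In case (b) put
\[
 p(T,y)=\max_\gamma\Bigl(\bigl|\{v\in T\mid\gamma\text{ meets }U_v\}\bigr|-\frac{\operatorname{length}(\gamma)}r\Bigr),
\]
where $\gamma$ runs through the paths starting at $y$. Conditions (i) and (ii) are clear, and (iii) follows by prepending a step to a path. If $y\in U_v$, then every $\gamma$ meets $U_v$, so $v$ is full at $y$. This gives (iv). A maximizing path has non-negative value. Its length $\ell$ therefore satisfies $\ell/r\le C+\ell/(4r)$, so $\ell\le2rC$. Hence $v$ is idle at $y$ unless $U_v$ meets the ball of radius $2rC$ about $y$. Each point lies in at most $C$ of the $U_v$, so $V(A)$ is finite. Finally, the stabilizer of a non-empty finite subset of $V$ has a subgroup of finite index that fixes an element of $V$.
\end{proof}

\begin{theorem}\label{thm:vanishing}
In the $L$-case assume that $\cF$ contains all subgroups of order two. For every $x\in\pi_i\Omega_G(\IZ)$ there is $r$ such that $\res_Hx=0$ for all subgroups $H$ of finite index that admit an $r$-potential.
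\end{theorem}

Given an $r$-potential for $H$, we will construct a diagram of $H$-categories
\begin{equation}\label{eq:main}
\vcenter{\xymatrix{
 \cT_r\ar[rr]^-{\Phi}\ar[d]_{\pi}&&\cP\ar[d]^{I}\\
 \cQ_2\ar[r]&\cQ_1\ar[r]&\cO
}}
\end{equation}
with the following properties.
\begin{enumerate}
\item There are transverse families $(\cO_S)$ and $(\cP_S)$, indexed by the finite subsets of $V$, with $\cO_\emptyset=\cQ_1$, $\cP_\emptyset=0$ and $I(\cP_S)\subseteq\cO_S$. This is Proposition~\ref{prop:OP}.
\item The diagram commutes up to an equivalence of $H$-functors.
\item If the positions of $X\in\cT_r$ lie in a non-empty set $A$ of diameter at most $r$, then $\Phi X\in\cP_{V(A)}$.
\end{enumerate}
The last two properties are Proposition~\ref{prop:Phi}. Let $\Sigma$ be the collection of all subsets of the sets $V(A)$, for $A$ as in (3).

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
By Lemma~\ref{lem:T} there is $r$ such that $\partial x\in\pi_{i-1}\Omega_G(\cQ_2)$ comes from $\Ob_G(\cT[r])$. Suppose that $H$ admits an $r$-potential. In the $L$-case apply $\Sq$ to~\eqref{eq:main}. By (3), $\cT[r]$ is mapped to $\cP[\Sigma]$. So by (2) the composite
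\[
 \Ob_H(\cT[r])\longrightarrow\Omega_H(\cQ_1)\longrightarrow\Ob_H(\cO[\Sigma])
\]
factors through $\Ob_H(\cP[\Sigma])$. By (1) and Lemma~\ref{lem:transverse}, this spectrum is zero and the second arrow is an equivalence. Hence the first arrow is zero. It follows that $\partial\res_Hx$ vanishes in $\pi_{i-1}\Omega_H(\cQ_1)$, and Lemma~\ref{lem:Q} gives $\res_Hx=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that $\cF$ contains all subgroups of order two. Let $g$ have order two and choose $r\ge d_G(1,g)$. The subgroup $J=\langle\alpha_{4r}(g)\rangle$ is hyperelementary, so $\ol J$ admits an $r$-potential. The non-empty set $V(\{1,g\})$ is invariant under $g\in\ol J$. Hence $\langle g\rangle\in\cF$.

Now let $x\in\pi_i\Omega_G(\IZ)$ and take $r$ from Theorem~\ref{thm:vanishing}. By Lemma~\ref{lem:potential} we have $\res_{\ol J}x=0$ for all hyperelementary $J\subseteq F_{4r}$. Theorem~\ref{thm:SD} and Proposition~\ref{prop:transfer} below give $x=0$.
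\end{proof}

\section{The transfer}

For a finite group $F$, let $\Sw(\IZ,F)$ be the Grothendieck group of $\IZ F$-lattices with respect to all short exact sequences. Let $\GW(\IZ,F)$ be the Witt group of lattices with an invariant unimodular symmetric form. We use the first in the $K$-case and the second in the $L$-case, and write $1$ for the class of the trivial lattice $\IZ$.

\begin{theorem}[Swan~\cite{Swan}, Dress~\cite{Dress}]\label{thm:SD}
In both groups, $1$ is a sum of classes induced from hyperelementary subgroups. For every prime $q$ there is an integer $m$ prime to $q$ such that $m\cdot1$ is a sum of classes induced from $q$-hyperelementary subgroups.
\end{theorem}

If $q$ does not divide $|F|$, then $q$-hyperelementary subgroups are cyclic. So $m\cdot1$ is a sum of classes induced from cyclic subgroups for some $m\ge1$. If $F$ is a $p$-group, $m$ can be taken to be a power of $p$.

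\begin{proposition}\label{prop:transfer}
Let $\alpha\colon G\to F$ be an epimorphism onto a finite group and let $x\in\pi_i\Omega_G(\IZ)$. Suppose that $m\cdot1$ is a sum of classes induced from subgroups $J\subseteq F$ with $\res_{\alpha^{-1}(J)}x=0$. Then $mx=0$.
\end{proposition}

\begin{proof}
This is the induction argument of~\cite[Sections~5 and~6]{BL}. A $\IZ F$-lattice $M$ defines via $\alpha$ a $G$-functor $M\otimes-\colon\IZ\to\IZ$. A short exact sequence of lattices gives a cofiber sequence of $G$-functors. By additivity $\Sw(\IZ,F)$ acts on $\pi_i\Omega_G(\IZ)$. In the $L$-case an invariant form makes $M\otimes-$ preserve the duality, and an invariant Lagrangian makes it factor through a metabolic category. So $\GW(\IZ,F)$ acts. In both cases $1$ acts as the identity. If $M$ is induced from $J$, then $M\otimes-$ factors through the diagonal $\IZ\to\ind_{\alpha^{-1}(J)}^G\IZ$, and therefore annihilates $x$.
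\end{proof}

\section{The categories $\cO$ and $\cP$}

Let $V$ be an $H$-set. Let $\IN^{(V)}$ be the set of finitely supported families $k=(k_v)_{v\in V}$ of non-negative integers, ordered componentwise. We write $e_v$ for the unit vectors.

An object of the dg category $\cO$ is a chain complex $Z=\bigoplus_{k\in\IN^{(V)}}Z_k$ in which each $Z_k$ is a bounded graded labeled module. We require that the components $Z_k\to Z_{k'}$ of the differential are $1$-causal and vanish unless $k'\le k$, and that the diagonal components make each $Z_k$ an object of $\cQ_1$. A morphism $Z\to Z'$ is a homogeneous homomorphism whose components $Z_k\to Z'_{k'}$ are $1$-causal and for which there is a constant $c$ such that
\begin{equation}\label{eq:bound}
 k'_v\le k_v+c\quad\text{for all }v\in V
\end{equation}
whenever the component is non-zero. The group $H$ acts on positions and on indices.

The dg subcategory $\cP$ consists of the objects with $Z_0=0$ and the morphisms whose non-zero components also satisfy $\supp k'\subseteq\supp k$. Let $I\colon\cP\to\cO$ be the inclusion. For finite $S\subseteq V$ let $\cO_S$ and $\cP_S$ be the thick subcategories generated by the objects \emph{supported on $S$}, that is, with $Z_k=0$ unless $\supp k\subseteq S$. Clearly $\cO_\emptyset=\cQ_1$ and $\cP_\emptyset=0$.

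If a set of indices spans a subcomplex of $Z$, then the resulting short exact sequence is split by morphisms once the differentials are forgotten. It is therefore a cofiber sequence in $\cO$, and in $\cP$ if $Z$ belongs to $\cP$.

\begin{proposition}\label{prop:OP}
The families $(\cO_S)$ and $(\cP_S)$ are transverse.
\end{proposition}

\begin{proof}
Let $Y\in\cO$ be supported on $S'$. Let $Y^m$ be the subcomplex given by $k_v\le m$ for all $v\in S'\setminus S$. It has a finite filtration on whose quotients these coordinates $k_v$ are constant. A translation of the indices, which satisfies~\eqref{eq:bound} in both directions, identifies each quotient with an object supported on $S\cap S'$. So $Y^m\in\cO_{S\cap S'}$. If $Z$ is supported on $S$, then~\eqref{eq:bound} gives $\Hom(Z,Y)=\bigcup_m\Hom(Z,Y^m)$. Hence $\Gamma_SY=\colim_mY^m$ lies in $\Ind\cO_{S\cap S'}$.

In $\cP$ we even have $\Hom(Z,Y)=\Hom(Z,Y^0)$, and $Y^0$ is supported on $S\cap S'$.
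\end{proof}

\section{The functor $\Phi$}

Fix an $r$-potential $(V,p)$ for $H$, and let $\Sigma$ be as in Section~\ref{sec:core}. Since $H$ has finite index, there are only finitely many $H$-orbits of sets $A$ of diameter at most $r$. So the members of $\Sigma$ have bounded cardinality.

\subsection{The resolution}
For $v\in V$ let $M_v$ be the graded free abelian group with basis $u_0,u_1,u_2,\dots$, where $u_j$ has degree $j$. Define $\delta_v$ by $u_j\mapsto u_{j-1}$ and $u_0\mapsto0$. Form the graded tensor product of all $M_v$, with almost all factors equal to $u_0$. It is a sum of summands $M_k$ of rank one, $k\in\IN^{(V)}$. Let $M$ be the sum of those $M_k$ with $\supp k\in\Sigma$. By the Koszul sign rule the $\delta_v$ act on $M$ and anticommute for different $v$. Put
\[
 \delta=\sum_v\delta_v,\qquad t=\delta^2=\sum_v\delta_v^2 .
\]
These sums are finite on each element. The group $H$ acts on $M$ by permuting the factors, and the action commutes with $\delta$.

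For $X\in\cT_r$ and a morphism $\varphi=\sum_jt^j\varphi_j$ define
\[
 \Psi X=M\otimes X,\qquad D=\delta\otimes1+1\otimes d-t\otimes h,\qquad\Psi\varphi=\sum_jt^j\otimes\varphi_j .
\]
The operator $\delta\otimes1$ anticommutes with the other two terms of $D$. Hence
\[
 D^2=t\otimes1-t\otimes(dh+hd)+t^2\otimes h^2=0 .
\]
Since $\Psi\varphi$ commutes with $\delta\otimes1$ in the graded sense, $\Psi$ respects the differentials on morphisms. It clearly respects composition.

\subsection{The heights}
Let $T(k)=\{v\mid k_v\text{ is odd}\}$ and put
\[
 \theta_k(y)=r\Bigl(\sum_v\lceil k_v/2\rceil-p\bigl(T(k),y\bigr)\Bigr).
\]
We label $(\Psi X)_k=M_k\otimes X$ by giving the summand that comes from the label $(y,s)$ of $X$ the label $(y,s+\theta_k(y))$. Each $\theta_k$ is $1$-Lipschitz, $\theta_0=0$, and $\theta_{k+2e_v}=\theta_k+r$. Moreover
\begin{equation}\label{eq:theta}
 \theta_{k+e_v}(y)-\theta_k(y)=
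 \begin{cases}
  r\bigl(1-\Delta_v(T(k),y)\bigr)&\text{if $k_v$ is even,}\\
  r\,\Delta_v(T(k)\setminus\{v\},y)&\text{if $k_v$ is odd.}
 \end{cases}
\end{equation}

\begin{lemma}
With these labels $\Psi$ is an $H$-functor $\cT_r\to\cO$.
\end{lemma}

\begin{proof}
The differences~\eqref{eq:theta} are non-negative, so $\delta\otimes1$ is $1$-causal. Let $\psi$ be $(2,jr)$-causal. Consider a non-zero component of $t^j\otimes\psi$, from index $k$ and original label $(y,s)$ to index $k'$ and original label $(y',s')$. Then $\theta_k=\theta_{k'}+jr$. So the height drops by
\[
 (s-s'+jr)+\theta_{k'}(y)-\theta_{k'}(y')\ \ge\ 2d_G(y,y')-d_G(y,y')=d_G(y,y').
\]
Thus $t^j\otimes\psi$ is $1$-causal. This applies to $1\otimes d$, to $t\otimes h$ and to $\Psi\varphi$. None of these maps increases $k$, and the diagonal components of $D$ are $\pm d$. Finally $\theta_{gk}(gy)=\theta_k(y)$ for $g\in H$. So the action of $H$ on $M$ gives natural isomorphisms $g\Psi X\cong\Psi(gX)$ that are compatible with products in $H$.
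\end{proof}

The subcomplex $M_0\otimes X$ is the image of $X$ under $\cT_r\to\cQ_2\to\cQ_1\to\cO$. Since $\Psi\varphi$ does not increase $k$, the formula
\[
 \Phi X:=\bigl(\Psi X/(M_0\otimes X)\bigr)[-1]
\]
defines an $H$-functor $\Phi\colon\cT_r\to\cP$. To obtain commutativity of~\eqref{eq:main} we need $\Psi$ to vanish. The proof below shows this on objects whose positions have diameter at most $r$, and only these objects enter $\cT[r]$. So \emph{in~\eqref{eq:main} we replace $\cT_r$ by its full subcategory on these objects}. This changes neither $\cT[r]$ nor the proof of Theorem~\ref{thm:vanishing}.

\begin{proposition}\label{prop:Phi}
Let the positions of $X\in\cT_r$ lie in a non-empty set $A$ of diameter at most $r$, and let $S=V(A)$. Then $\Phi X\in\cP_S$, and $\Psi X\simeq0$ in $\cO$. Consequently~\eqref{eq:main} commutes up to an equivalence of $H$-functors.
\end{proposition}

\begin{proof}
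We use the following observation for $M$ and its subquotients. If $\sigma$ is an odd operator with $\delta\sigma+\sigma\delta=1$, then $\sigma$ commutes with $t=\delta^2$, and therefore $\sigma\otimes1$ is a contraction for $D$. Let $\Psi^SX\subseteq\Psi X$ be the subcomplex given by $\supp k\subseteq S$.

We first show that $\Psi^SX$ is contractible in $\cO$. Choose $v$ that is full at all points of $A$; then $v\in S$. Let $\sigma$ act on the factor $M_v$ by
\[
 u_{2j}\mapsto u_{2j+1},\qquad u_{2j+1}\mapsto0 .
\]
Then $\delta_v\sigma+\sigma\delta_v=1$, and $\sigma$ anticommutes with $\delta_w$ for $w\ne v$. By the first case of~\eqref{eq:theta}, $\sigma\otimes1$ preserves heights. It preserves positions and satisfies~\eqref{eq:bound} with $c=1$. So it is a contraction in $\cO$.

Next we show that $\Psi X/\Psi^SX$ is zero in $\cP$. Filter it by $|\supp k|$. The filtration is finite, because the members of $\Sigma$ have bounded cardinality. Each quotient is a direct sum of complexes
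\[
 \Bigl(\bigotimes_{v\in S'}M_v/\IZ u_0\Bigr)\otimes X,\qquad S'\in\Sigma,\quad S'\not\subseteq S .
\]
For each such $S'$ choose $w\in S'\setminus S$, and let $\sigma'$ act on the factor $M_w/\IZ u_0$ by
\[
 u_{2j+1}\mapsto u_{2j+2},\qquad u_{2j+2}\mapsto0 .
\]
Again $\delta\sigma'+\sigma'\delta=1$. Since $w$ is idle at all points of $A$, the second case of~\eqref{eq:theta} shows that $\sigma'\otimes1$ preserves heights. It also preserves positions and $\supp k$, and satisfies~\eqref{eq:bound} with $c=1$. So the sum of these maps over $S'$ is a contraction in $\cP$.

The second step shows that $\Phi X$ is equivalent to $(\Psi^SX/(M_0\otimes X))[-1]$, which is supported on $S$. Both steps together give $\Psi X\simeq0$ in $\cO$. Hence in the cofiber sequence of $H$-functors
\[
 I\Phi X\longrightarrow M_0\otimes X\longrightarrow\Psi X
\]
the first map is an equivalence.
\end{proof}

This completes the proof of Theorems~\ref{thm:vanishing} and~\ref{thm:main}.

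\appendix

\section{Applications and examples}

\subsection{Sharpness}

\begin{example}\label{ex:sharp}
Let $G=\IZ$, and let $\cF$ consist of the trivial subgroup. Let $E$ have vertex set $\IZ$, with the sets of diameter at most $N$ as simplices. This is a free $G$-complex of dimension $N$. Send $y$ to the barycenter of $\{y,\dots,y+N\}$. This is a $G$-map with Lipschitz constant $\varepsilon=2/(N+1)$. Thus $\varepsilon\to0$ and $(N+1)\varepsilon=2$, for all subgroups of finite index at once. But the $K$-theory assembly map for the ring $\IZ/4$ is not surjective. Elements of its image in $K_1(\IZ/4[z^{\pm1}])$ have determinant $\pm z^j$, so the unit $1+2z$ is not in the image. Hence the condition $(N+1)\varepsilon\to0$ cannot be weakened to $\varepsilon\to0$ with $(N+1)\varepsilon$ bounded.
\end{example}

The same construction with F{\o}lner sets gives arbitrarily contracting $G$-maps to finite-dimensional complexes with finite stabilizers, for every finitely generated amenable group $G$. This explains the second limitation in the Introduction.

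\subsection{Groups with small F{\o}lner sets}
We say that $G$ has \emph{small F{\o}lner sets} if for every $q\in(0,1)$
\begin{equation}\label{eq:folner}
 \inf_{W,R}\ q^R\cdot\frac{|WB_R|}{|W|}\cdot\log\bigl(2|WB_R|\bigr)=0,
\end{equation}
where $W$ runs through the non-empty finite subsets of $G$ and $R$ through $\IN$. Groups of subexponential growth have this property: take $W=\{1\}$. So do groups with sets $W_R$ such that $|W_RB_R|/|W_R|$ is bounded and $\log\log|W_R|=o(R)$.

\begin{proposition}\label{prop:covers}
Let $G$ have small F{\o}lner sets. For every $n$ there is a finite set $\cL_n$ of finitely generated subgroups of $G$ with the following property. Every subgroup $H$ of finite index admits a family $(U_v)_{v\in V}$ as in Definition~\ref{def:small}\,(b), in which each stabilizer is conjugate in $G$ to a member of $\cL_n$.
\end{proposition}

\begin{proof}
Let $b=|B_1|$ and $\beta=|B_n|$. Choose $q\in(0,1)$ with $(3e^2)^\beta\,b\,(1-q)^{1/n}\le\frac12$. By~\eqref{eq:folner} we can choose $W$ and $R$ such that $w=|W|$, $w'=|WB_R|$ and $\tau=1+2\log(2w')$ satisfy
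\[
 \tau q^Rw'/w\le1-q .
\]
Next choose $L\ge1$ so large that $\kappa=(L+1)\beta$ satisfies
\begin{equation}\label{eq:L}
 4w'^2\kappa\,(R+1)\,(3e^2)^\kappa\,b^L\,(1-q)^{L/n}\le1 .
\end{equation}
None of these choices depends on $H$. Let $Y=H\backslash G$ be the Schreier graph, with its path metric $d_Y$.

\emph{Step 1: a random partition of $Y$.} For $i=(x,j)\in Y\times\{1,\dots,w\}$ let $C_i$ be the set of $y\in Y$ such that $xg=y$ for at least $j$ elements $g\in W$. Discard the empty $C_i$. Each $y$ lies in $C_i$ for exactly $w$ indices $i$. If $d_Y(y,C_{(x,j)})\le R$, then $xg=y$ for at least $j$ elements $g\in WB_R$. So at most $w'$ of the $C_i$ are within distance $R$ of $y$. The $R$-neighborhood of $C_{(x,j)}$ lies in $xWB_R$. It has at most $w'$ points, and its diameter is bounded independently of $H$.

Let $\mu=\min\{1,\tau/w\}$. Take independent random variables $\xi_i\in\{-1,0,\dots,R\}$ with $\IP(\xi_i\ge j)=\mu q^j$ for $0\le j\le R$, and put
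\[
 a(y)=\max_i\bigl(\xi_i-d_Y(y,C_i)\bigr).
\]
This is a $1$-Lipschitz function. An index that attains the maximum is a \emph{winner} at $y$. We define two kinds of bad events.

For $y\in Y$ let $E_y$ be the event that $\xi_i=-1$ for all $i$ with $y\in C_i$. Its probability is $(1-\mu)^w\le e^{-\tau}$.

For a path $\gamma$ of length $L$ let $A_\gamma$ be its $n$-neighborhood. This is a connected set with at most $\kappa$ points. Let $E_\gamma$ be the event that $a\ge0$ on $A_\gamma$ and that more than $L/n$ indices win at some point of $A_\gamma$. We claim that
\begin{equation}\label{eq:prob}
 \IP(E_\gamma)\le(R+1)(3e)^\kappa(1-q)^{L/n}.
\end{equation}
There are at most $(R+1)3^\kappa$ functions $a_0\colon A_\gamma\to\{0,\dots,R\}$ that are $1$-Lipschitz. Fix one, and let $m_i=\min_{y\in A_\gamma}(a_0(y)+d_Y(y,C_i))$. If $a=a_0$ on $A_\gamma$, then $\xi_i\le m_i$ for all $i$, with equality for the winners. By Markov's inequality, the probability that this happens with more than $L/n$ winners is at most
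\[
 (1-q)^{L/n}\prod_i\Bigl(\IP(\xi_i<m_i)+\frac{\IP(\xi_i=m_i)}{1-q}\Bigr).
\]
A factor with $m_i\ne R$ equals $1$. There are at most $\kappa w'$ factors with $m_i=R$, and each is at most $\exp(\mu q^R/(1-q))\le\exp(1/w')$. This proves~\eqref{eq:prob}.

We now apply the Lov\'asz Local Lemma~\cite[Lemma~5.1.1]{AS}. It says that finitely many events can be avoided simultaneously if they have weights $z_E\in[0,1)$ with $\IP(E)\le z_E\prod_{E'}(1-z_{E'})$, where $E'$ runs through the other events that share a variable with $E$. Say that $E_y$ is located at $\{y\}$ and $E_\gamma$ at $A_\gamma$. An event depends only on those $\xi_i$ for which $C_i$ is within distance $R$ of its location. For each $y$ there are at most $w'^2$ points $y'$ such that some $C_i$ is within distance $R$ of both. Each point lies in at most $\kappa b^L$ of the $A_\gamma$. Give $E_y$ the weight $z=1/(4w'^2)$ and $E_\gamma$ the weight $z/(\kappa b^L)$. Then the events whose location contains a given point have total weight at most $2z$. Since $1-u\ge e^{-2u}$ for $0\le u\le\frac12$, the product $\prod_{E'}(1-z_{E'})$ is at least $e^{-j}$ for an event whose location has $j$ points. The hypothesis of the lemma holds for $E_y$ because $e^{-\tau}=z/e$. It holds for $E_\gamma$ by~\eqref{eq:L} and~\eqref{eq:prob}.

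Fix an outcome without bad events, so that $a\ge0$ everywhere, and assign to each point one of its winners. We obtain a partition of $Y$ into sets $Y_i$, each contained in the $R$-neighborhood of $C_i$, such that every $A_\gamma$ meets at most $L/n$ of them.

\emph{Step 2: lifting to $G$.} There is $\rho$, independent of $H$, such that the $(L+n)$-neighborhood of each non-empty $Y_i$ lies in a ball $Y_i^+$ of radius $\rho$. Let $V$ be the $H$-set of pairs $(i,K)$, where $K$ is a connected component of the preimage of $Y_i^+$ in the Cayley graph. Let $U_{(i,K)}$ be the set of points of $K$ that map to the $n$-neighborhood of $Y_i$. Every ball of radius $n$ lies in one of these sets. A path of length $L$ that meets $U_{(i,K)}$ is contained in $K$. So it meets at most one member for each $i$, and at most $L/n$ members in all. Hence a path of length $\ell$ meets at most $L/n+\ell/n$ members.

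The component $K$ is a connected covering of the graph $Y_i^+$. The fundamental group of this graph is generated by loops of length at most $2\rho+1$ at the center. So the stabilizer of $(i,K)$ is conjugate to a subgroup generated by a subset of $B_{2\rho+1}$. Let $\cL_n$ be the set of these subgroups.
\end{proof}

Let $\cH$ be the family of subgroups of $G$ that contain a subgroup of finite index whose image in every finite quotient of $G$ is hyperelementary. It is closed under overgroups of finite index.

\begin{theorem}\label{thm:folner}
A group with small F{\o}lner sets is a weak Farrell-Hsiang group with respect to $\cH$. In particular it satisfies the $K$- and $L$-theoretic Farrell-Jones Conjecture with coefficients in additive categories with respect to $\cH$.
\end{theorem}

\begin{proof}
Subgroups and quotients of hyperelementary groups are hyperelementary. Since $\cL_n$ is finite, there is a finite quotient $F_n$ in which every member of $\cL_n\setminus\cH$ has non-hyperelementary image. If $J\subseteq F_n$ is hyperelementary, then no such member is conjugate to a subgroup of $\ol J$. So $\ol J$ is $n$-small by Proposition~\ref{prop:covers}.
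\end{proof}

\begin{corollary}\label{cor:rational}
Let $G$ be a finitely generated residually finite group with small F{\o}lner sets, for instance one of subexponential growth. Then for all coefficients $\cA$ the $K$- and $L$-theoretic assembly maps for $\VCyc$ are rational isomorphisms. If $G$ is residually a finite $p$-group, they are isomorphisms after inverting $p$.
\end{corollary}

\begin{proof}
Let $\cF$ be the family of finitely generated virtually abelian subgroups. These groups satisfy the conjecture with coefficients for $\VCyc$~\cite{BFL}. By the transitivity principle~\cite[Section~1]{BLI}, the assembly maps for $\VCyc$ and for $\cF$ can therefore be identified.

Let $x\in\pi_i\Omega_G(\IZ)$ and take $r$ from Theorem~\ref{thm:vanishing}. Choose a finite quotient $F$ in which every non-abelian member of $\cL_{4r}$ has non-abelian image. If $G$ is residually $p$, choose $F$ to be a $p$-group. For cyclic $J\subseteq F$ the preimage $\ol J$ is $4r$-small with respect to $\cF$, by Proposition~\ref{prop:covers}. Hence $\res_{\ol J}x=0$. Proposition~\ref{prop:transfer} and the remark after Theorem~\ref{thm:SD} give $mx=0$ for some $m\ge1$, which is a power of $p$ in the second case.
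\end{proof}

The last example separates our hypothesis from that of~\cite{BL}.

\begin{example}\label{ex:strict}
For $p=2,3$ let $G_p$ be a finitely generated branch $p$-group of subexponential growth~\cite{BGS}, and let $G=G_2\times G_3$. By Theorem~\ref{thm:folner}, $G$ is a weak Farrell-Hsiang group with respect to $\cH$. We show that it is not a Farrell-Hsiang group with respect to $\cH$.

A hyperelementary product of a $2$-group and a $3$-group has a cyclic factor. Since the $G_p$ are residually finite torsion groups, it follows that every member of $\cH$ has finite image in $G_2$ or in $G_3$. For every $j$, each $G_p$ has a subgroup of finite index that is a product of $j$ infinite groups. So $\IN^j$ embeds quasi-isometrically in each $G_p$, and we embed it diagonally in $G$.

Suppose that maps $f$ as in~\cite[Definition~1.1]{BL} exist, with dimension bound $N$. Use those for the trivial subgroup of $F_n$. For $n>N+1$ the sets $\{y\mid f_v(y)>0\}$ form a cover of $G$ of multiplicity at most $N+1$, and every open ball of radius $n$ lies in one of them. Up to translation there are finitely many of these sets, and each is a finite union of orbits of a member of $\cH$. So each has finite image in one of the factors, and they meet $\IN^j$ in uniformly bounded sets. Thus $\IN^j$ has asymptotic dimension at most $N$, which is false for $j>N$.
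\end{example}

\end{document}
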